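\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[unicode]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\sphere}{\mathbb S^3}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Nb}{\mathfrak N}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}

\title[Realization by embeddings is undecidable]{Realizing maps between three-manifolds by embeddings is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

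\begin{abstract}
We prove that no algorithm decides whether a map between compact $3$-manifolds is homotopic to an embedding. Both manifolds can be fixed: the target may be any closed $3$-manifold whose fundamental group is not virtually free, and the source is one side of a suitable closed surface in the $3$-sphere. We deduce that periodic embeddability of $2$-complexes in $\R^3$ is undecidable, and so is a homological realization problem for closed surfaces in the $3$-sphere. The main ingredient is a construction that turns an automorphism of a free quotient of a $3$-manifold group into a homeomorphism of a submanifold, while keeping control of the representations in $\Z^2\ast\Z$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The exterior of a non-trivial knot has essentially one embedding in the $3$-sphere $\sphere$ \cite{GorLue}. A $3$-manifold with boundary of higher genus can have infinitely many, obtained for instance by twisting along annuli \cite{Mot}, \cite{LeeLee}. Fundamental groups tell these embeddings apart. Bellettini, Paolini and Wang \cite{BPW} show that a closed surface in $\sphere$ is determined by a diagram of fundamental groups together with intersection forms. For a connected surface $\Sigma$ with sides $X$ and $X'$, the diagram is the span
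\begin{equation}\label{eq:span}
\pi_1(X)\leftarrow\pi_1(\Sigma)\rightarrow\pi_1(X').
\end{equation}
A complete invariant becomes a classification once its values are known. This leads to the \emph{realization problem}: which homomorphisms between fundamental groups of $3$-manifolds are induced by embeddings?

When no homomorphism is prescribed, the known results point towards an algorithmic answer. Matou\v sek, Sedgwick, Tancer and Wagner \cite{MSTW} decide whether a compact $3$-manifold or a finite $2$-complex embeds in $\sphere$, a problem that is NP-hard \cite{MRST}. Schmalian \cite{Sch} decides whether one $3$-manifold is a Dehn filling of another, by solving a special class of quadratic Diophantine equations. See \cite[Section 2]{BelDet} for an overview, and \cite{AFW2} for many other decidable problems in dimension three. In high dimensions, on the other hand, Hilbert's tenth problem is a known source of undecidable embedding problems \cite{NabWei}, \cite{ManWei}.

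Our purpose is to show that the realization problem is undecidable already in dimension three. Manifolds and maps are piecewise linear, and $3$-manifolds are connected. They need not be compact or orientable unless we say so.

\begin{theorem}\label{thm:main}
Let $N$ be a $3$-manifold such that $\pi_1(N)$ contains $\Z^2$ or the fundamental group of a closed hyperbolic $3$-manifold, and let $S\subset\mathbb N$ be recursively enumerable. Then there exist a compact $3$-manifold $M\subset\sphere$ with connected boundary and a computable sequence of maps $f_n:M\to N$ for which the following are equivalent:
\begin{enumerate}
\item $n\in S$;
\item $f_n$ is homotopic to an embedding;
\item some embedding $M\to N$ induces the same homomorphism of fundamental groups as $f_n$, up to conjugation.
\end{enumerate}
If $\pi_1(N)$ contains $\Z^2$, then $M$ can be chosen to depend only on $S$.
\end{theorem}

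Taking for $S$ a set that is not recursive, we obtain the following.

\begin{corollary}\label{cor:closed}
Let $N$ be a closed $3$-manifold whose fundamental group is not virtually free, for instance any closed aspherical $3$-manifold. There is a compact $3$-manifold $M$ such that no algorithm decides whether a given map $M\to N$ is homotopic to an embedding.
\end{corollary}

Some hypothesis on $N$ is needed, since for $N=\sphere$ the problem is decidable by \cite{MSTW}.

A \emph{$k$-periodic $2$-complex} is a $\Z^k$-cover of a finite simplicial $2$-complex. It is specified by the finite complex and a $\Z^k$-valued $1$-cocycle. An embedding of it in $\R^3$ is \emph{periodic} if it takes the deck transformations to the corresponding translations by $\Z^k\subset\R^3$. In contrast with the theorem of \cite{MSTW} on finite complexes, we have:

\begin{corollary}\label{cor:periodic}
For $N$ as in Theorem \ref{thm:main}, there is a finite $2$-complex $K$ such that no algorithm decides whether a given map $K\to N$ is homotopic to an embedding. For $k=2,3$, no algorithm decides whether a $k$-periodic $2$-complex has a periodic embedding in $\R^3$.
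\end{corollary}

The construction also applies to surfaces in $\sphere$. With one leg of the span \eqref{eq:span} fixed, one cannot decide what the other leg may do in homology.

\begin{corollary}\label{cor:surfaces}
There is a compact $3$-manifold $X\subset\sphere$ with connected boundary $\Sigma$ for which the following problem is undecidable. Given $y_1,y_2\in H_1(\Sigma)$, is there an embedding of $X$ in $\sphere$ such that $y_1$ and $y_2$ are null-homologous in the closure of the complement?
\end{corollary}

If one prescribes instead disjoint simple closed curves that are to be null-homotopic in the complement, the problem is decidable: attach $2$-handles along the curves and apply \cite{MSTW}.

Theorem \ref{thm:main} is proved by a reduction from Hilbert's tenth problem. We bound the set of realizable homomorphisms from both sides. Enough of them are produced by twisting along annuli. Conversely, if $M$ contains a trefoil exterior $E$, then each of the relevant embeddings of $M$ gives a representation of $\pi_1(M\setminus E)$ in $\Z^2\ast\Z$. The central step is the twisting theorem (Theorem \ref{thm:twist}). It cuts $M$ open along a surface, except along finitely many annuli, so that a new twist becomes available. The annuli are chosen so that every representation of the smaller manifold can still be corrected to one of $M$. For hyperbolic targets we also use Agol's virtual fibering theorem \cite{Ago}.

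Two algebraic ideas are borrowed. Multiplication is encoded by counting letters in words of the form $(a^ib)^j$. This is due to B\"uchi and Senger \cite{BucSen}, and was applied to equations in groups by Ciobanu and Garreta \cite{CioGar}; see \cite{GraLev} for another appearance of Hilbert's tenth problem in $3$-manifold groups. Our conjugacy test (Proposition \ref{prop:test}) is modelled on the test words of Ivanov \cite{Iva} and Lee \cite{Lee}, although its proof does not use them.

Section \ref{sec:preli} collects facts about $\Z^2\ast\Z$ and trefoil exteriors. Section \ref{sec:marked} introduces marked manifolds, builds the manifold we start from, and proves the conjugacy test. The twisting theorem occupies Section \ref{sec:twist}. Theorem \ref{thm:main} and its corollaries are proved in Section \ref{sec:proof}, and Section \ref{sec:examples} contains an example and the cases left open.

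\section{Preliminaries}\label{sec:preli}

We write $\Nb(\cdot)$ for a regular neighborhood and $\sim$ for conjugacy. Handlebodies are orientable. Base points are omitted when only conjugacy classes matter. We put
\[
A=\Z^2,\qquad G=A\ast\langle u\rangle,
\]
where $u$ has infinite order. Let $\pr:G\to A$ be the retraction that kills $u$, and $\chi:G\to\Z$ the exponent sum of $u$. The \emph{letters} of $G$ are the non-trivial elements of its two factors.

\begin{lemma}\label{lem:G}
The group $G$ has the following properties.
\begin{enumerate}
\item Let $H\leqslant G$ be abelian. If $\pr(H)\neq0$, then $\pr$ is injective on $H$. If $\chi(H)\neq0$, then $H$ is cyclic.
\item If $g\notin\langle u\rangle$, only the identity commutes with both $u$ and $gug^{-1}$.
\item Conjugate cyclically reduced words of length at least two are cyclic permutations of each other.
\item If $x^2y^3$ is a square in $G$, then $x$ and $y$ commute.
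\end{enumerate}
\end{lemma}
\begin{proof}
An abelian subgroup of $G$ is cyclic or conjugate into $A$, the centralizer of $u$ is $\langle u\rangle$, and $\langle u\rangle$ is malnormal. These facts and (3) are standard properties of free products \cite[Section 4.1]{MKS}, and they give (1) and (2).

Lyndon and Sch\"utzenberger \cite{LynSch} prove that elements of a free group with $x^iy^j=z^k$, where $i,j,k\geq2$, lie in a cyclic subgroup. Suppose $[x,y]\neq1$ in $G$. Choose a homomorphism $A\to\Z$ that kills no letter of the reduced word for $[x,y]$. Then $[x,y]$ survives in the free group $\Z\ast\langle u\rangle$, so $x^2y^3$ is not a square. This proves (4).
\end{proof}

\begin{definition}[\textbf{Property (C)}]
A group has property (C) if it is torsion-free and the centralizer of each non-trivial element is abelian.
\end{definition}

Free groups, $\Z^2$, and fundamental groups of closed hyperbolic $3$-manifolds have property (C). It is preserved by taking the free product with $\Z$.

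The \emph{longitude} of a trefoil exterior $E$ is the essential simple closed curve in $\partial E$ that is null-homologous in $E$, with either orientation. The next lemma is a form of the classical fact that a knot exterior with compressible boundary sits in a $3$-manifold as a cube with a knotted hole.

\begin{lemma}\label{lem:trefoil}
Let $Y$ be an orientable $3$-manifold such that $\pi_1(Y)$ has property \textup{(C)}. Let $E$ be a trefoil exterior in its interior, with longitude $\mu$, and put $Y^\circ=\overline{Y\setminus E}$. Then every loop in $E$ is null-homotopic in $Y$. Moreover, there is an isomorphism
\[
\pi_1(Y^\circ)\cong\pi_1(Y)\ast\langle u\rangle
\]
under which $\mu\sim u$ and the inclusion $Y^\circ\subset Y$ induces the retraction that kills $u$.
\end{lemma}
\begin{proof}
By property (C), the image of $\pi_1(E)=\langle x,y\mid x^2=y^3\rangle$ in $\pi_1(Y)$ is abelian, and hence cyclic. So $\partial E$ is not $\pi_1$-injective, and the loop theorem gives a compressing disk $D$, which must lie outside $E$. The manifold $R=E\cup\Nb(D)$ is bounded by a sphere. Thus $\pi_1(R)$ injects into $\pi_1(Y)$, and being a quotient of $\pi_1(E)$, it is trivial or infinite cyclic. In the second case $\partial D$ would be the longitude and $R$ a punctured torus bundle, whose group is not cyclic. Hence $R$ is simply connected. In particular $\partial D$ generates $H_1(E)$, so it meets $\mu$ algebraically once.

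Now $Y^\circ$ is obtained from $\overline{Y\setminus R}$, whose group is $\pi_1(Y)$, by attaching $\Nb(D)$ as a $1$-handle with cocore $D$. Let $u$ generate $\pi_1(\partial R\cup\Nb(D))\cong\Z$. This gives the free product, and $u$ dies in $R$. The curve $\mu$ lies in $\partial R\cup\Nb(D)$ and crosses $D$ algebraically once. So $\mu\sim u$ for the right choice of generator.
\end{proof}

\begin{definition}[\textbf{Locally knotted arc}]\label{def:local}
An arc, or a $1$-handle with that core, is locally knotted if it meets some small ball in an arc tied in a trefoil. The ball is taken disjoint from all other objects under discussion. Removing a neighborhood of the arc from the ball, and shrinking slightly, leaves a trefoil exterior. We call it the \emph{local exterior} of the arc. It contains a meridian of the arc.
\end{definition}

\section{Marked manifolds}\label{sec:marked}

\subsection{Geometric and algebraic homomorphisms}
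Let $F$ be a free group of finite rank.

\begin{definition}[\textbf{Marked manifold}]
A marked manifold over $F$ consists of a compact orientable $3$-manifold $M$ with non-empty boundary, disjoint trefoil exteriors $E_0,\dots,E_r$ in its interior, and an epimorphism $\omega:\pi_1(M)\to F$ that kills every loop in every $E_j$. We fix a longitude $\mu$ of $E_0$ and put $M^\circ=\overline{M\setminus E_0}$.
\end{definition}

\begin{definition}[\textbf{Geometric homomorphism}]
A homomorphism $h$ from $F$ to a group $\Gamma$ is geometric for $M$ if it factors as
\[
F\xrightarrow{\ \kappa\ }\pi_1(V)\longrightarrow\Gamma,
\]
where $V$ is a handlebody and $\kappa\omega$ is induced, up to conjugation, by an embedding $M\to V$.
\end{definition}

\begin{definition}[\textbf{Algebraic homomorphism}]
A representation $\rho:\pi_1(M^\circ)\to G$ is \emph{admissible} if $\rho(\mu)\sim u$ and $\rho$ kills every loop in $E_1,\dots,E_r$. A homomorphism $\alpha:F\to A$ is algebraic for $M$ if $\pr\circ\rho=\alpha\omega$ on $\pi_1(M^\circ)$ for some admissible $\rho$.
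\end{definition}

Neither notion changes if $\omega$ is replaced by a conjugate.

\begin{lemma}\label{lem:necessary}
Let $M$ be marked over $F$, and let $f:M\to Y$ be an embedding in an orientable $3$-manifold whose group has property \textup{(C)}. If $\psi:\pi_1(Y)\to A$ and $\alpha:F\to A$ satisfy $\psi f_*=\alpha\omega$, then $\alpha$ is algebraic for $M$.
\end{lemma}
\begin{proof}
Regard $M$ as a subset of $Y$ and apply Lemma \ref{lem:trefoil} to $E_0\subset Y$. Let $\rho$ be the composition
\[
\pi_1(M^\circ)\to\pi_1(Y^\circ)\cong\pi_1(Y)\ast\langle u\rangle\xrightarrow{\psi\ast\mathrm{id}}G.
\]
Then $\rho(\mu)\sim u$ and $\pr\circ\rho=\alpha\omega$. The group $\pi_1(Y^\circ)$ again has property (C). So Lemma \ref{lem:trefoil}, applied to $E_j\subset Y^\circ$ for $j\geq1$, shows that $\rho$ is admissible.
\end{proof}

\begin{lemma}\label{lem:connected}
Every marked manifold $M$ over $F$ contains a marked manifold $M'$ over $F$ with connected boundary, such that homomorphisms geometric for $M$ are geometric for $M'$, and homomorphisms algebraic for $M'$ are algebraic for $M$.
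\end{lemma}
\begin{proof}
Drill out locally knotted arcs that miss the $E_j$ and join the components of $\partial M$. Add their local exteriors to the marking, and restrict $\omega$. Embeddings of $M$ restrict to $M'$. The map $\pi_1((M')^\circ)\to\pi_1(M^\circ)$ is onto, and its kernel is normally generated by the meridians of the arcs. Admissible representations for $M'$ kill these meridians, so they descend to $M$.
\end{proof}

\subsection{The initial manifold}
Our first marked manifold expresses membership in finitely generated subgroups.

\begin{proposition}\label{prop:initial}
Let $F$ be free on finitely many generators $s_k$, $z_i$, $p_{ij}$. There is a marked manifold $M_0\subset\sphere$ over $F$ with the following properties.
\begin{itemize}
\item[(a)] If $h:F\to\Gamma$ is such that, for each $i$, the element $h(z_i)$ lies in the subgroup generated by $h(p_{i1}),h(p_{i2}),\dots$, then $h$ is geometric.
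\item[(b)] Let $\alpha=(\alpha_1,\alpha_2):F\to A$ be algebraic, and fix $i$ and $\varepsilon\in\{1,2\}$. If $\alpha_\varepsilon(p_{ij})=0$ for all $j$, then $\alpha_\varepsilon(z_i)=0$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $V\subset\sphere$ be a ball with $1$-handles labelled $s_k$ and $p_{ij}$, and place a trefoil exterior $E_0$ inside the ball. Choose disjoint longitudinal annuli in $\partial E_0$, one for each $i$, and push their interiors off $E_0$. To the $i$-th annulus add, for each $j$, a tube that has both feet in a small disk and runs once through the handle $p_{ij}$. Call the resulting surface $\Sigma_i$. For each $k$ take an arc with ends on $\partial E_0$ that runs once through the handle $s_k$. These surfaces and arcs can be taken disjoint. Let $M_0$ be a regular neighborhood of their union with $E_0$.

The group $\pi_1(M_0)$ is obtained from $\pi_1(E_0)$ by adding generators $s_k,z_i,p_{ij},q_{ij}$ and relations
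\begin{equation}\label{eq:window}
z_i\,\mu\,z_i^{-1}=\mu\prod_j[p_{ij},q_{ij}].
\end{equation}
Here $q_{ij}$ is the meridian of a tube, and $z_i$ crosses $\Sigma_i$ from one boundary circle to the other, missing the tubes, and returns along $\partial E_0$. The relations \eqref{eq:window} already hold in $\pi_1(M_0^\circ)$. Let $\omega:\pi_1(M_0)\to F$ be the quotient by $\pi_1(E_0)$ and the $q_{ij}$. The inclusion $M_0\subset V$ induces $\omega$ followed by the map that kills the $z_i$.

(a) Let $\gamma_i$ be a word in $p_{i1},p_{i2},\dots$ with $h(\gamma_i)=h(z_i)$. Slide the second boundary circle of $\Sigma_i$ along the loop $\gamma_i$. This gives a homeomorphism of $\Sigma_i$ that fixes $\partial\Sigma_i$ pointwise, and hence a homeomorphism of $M_0$. Modulo the normal closure of $\mu$, it sends $z_i$ to $\gamma_iz_i$ and fixes the other generators. Composing these homeomorphisms with the inclusion gives an embedding $M_0\to V$ that induces $\kappa\omega$, where $\kappa$ fixes $s_k$ and $p_{ij}$ and sends $z_i$ to $\gamma_i$. Clearly $h$ factors through $\kappa$.

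(b) Let $G$ act on $\R$, with $(v_1,v_2)\in A$ acting as multiplication by $2^{v_\varepsilon}$ and $u$ as translation by $1$. Compose this action with an admissible representation for $\alpha$. Then $\mu$ acts as a non-trivial translation, and $p_{ij},q_{ij}$ act as translations. By \eqref{eq:window}, the action of $z_i$ commutes with that of $\mu$. So its linear part $2^{\alpha_\varepsilon(z_i)}$ equals $1$.
\end{proof}

\subsection{A conjugacy test}
To reglue a manifold along a surface, we shall need to recognize conjugate representations from finitely many conjugacy classes. We begin with a fact about words.

\begin{lemma}\label{lem:necklace}
Let $P,P'$ be words in any alphabet. If $Py$ and $P'y$ are cyclic permutations of each other for four different letters $y$, then $P=P'$.
\end{lemma}
\begin{proof}
The two words have the same length. Suppose they differ. Let $k$ be the smaller of the lengths of their longest common prefix and their longest common suffix. Reversing the words if necessary, we may assume that it is the length of the prefix. Then $P,P'$ begin with $Ua,Ub$ and end with $a'U',b'U'$, respectively, where $U,U'$ have length $k$ and $a,b,a',b'$ are letters with $a\neq b$.

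Let $\Delta$ be the formal sum of the subwords of length $k+2$ of $P$, minus the corresponding sum for $P'$. The cyclic words $Py$ and $P'y$ have the same subwords of length $k+2$, counted with multiplicity. Those containing the appended $y$ in an interior position are the same for both. Therefore
\[
\Delta=[yUb]+[b'U'y]-[yUa]-[a'U'y]
\]
for each of the four letters $y$. In particular, at most two words have a positive coefficient in $\Delta$. But $yUb$ has a positive coefficient whenever $y\neq a'$, which gives at least three such words.
\end{proof}

\begin{proposition}[\textbf{Conjugacy test}]\label{prop:test}
Let $\pi$ be a finitely generated group and $\hat\mu,\hat c\in\pi$. There is a finite set $\mathcal T\subset\pi$, containing $\hat c$ and $\hat c\hat\mu$, with the following properties.
\begin{enumerate}
\item Each element of $\mathcal T$ equals $\hat c$ or $\hat c^{\,2}$ modulo the normal closure of $\hat\mu$.
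\item Let $\rho_+,\rho_-:\pi\to G$ satisfy $\rho_+(\hat\mu)\sim u$ and $\pr\rho_+(\hat c)\neq0$. If $\rho_+(\gamma)\sim\rho_-(\gamma)$ for all $\gamma\in\mathcal T$, then $\rho_+$ and $\rho_-$ are conjugate.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mathcal H$ consist of $\hat c$ and the elements
\[
\hat c\,x\hat\mu x^{-1},\qquad \hat c\,(x\hat c)\hat\mu(x\hat c)^{-1},
\]
where $x$ runs through a finite generating set of $\pi$. Put
\[
\mathcal T=\{\,\eta\hat\mu^i,\ \ \hat c\hat\mu^i\eta\hat\mu^j\ \mid\ \eta\in\mathcal H,\ 0\leq i,j\leq5\,\}.
\]
Then (1) is clear. To prove (2), we may assume that $\rho_+(\hat\mu)=u$.

\textbf{Step $1$: $\rho_-(\hat\mu)\sim u$.}
Fix an injective homomorphism $\ell:A\to\R$, and represent $G$ in $\mathrm{SL}_2(\R[\zeta])$ by
\[
v\mapsto\begin{pmatrix}1&\ell(v)\zeta\\0&1\end{pmatrix}\quad(v\in A),\qquad
u\mapsto\begin{pmatrix}1&0\\1&1\end{pmatrix}.
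\]
The trace of a cyclically reduced word $v_1u^{k_1}\cdots v_mu^{k_m}$ is a polynomial of degree $m$, with leading coefficient $\prod\ell(v_i)k_i$. So no element has trace $0$, and the elements of trace $2$ are those conjugate into a factor. Apply the identity
\[
\tr(g)+\tr(gy^2)=\tr(y)\tr(gy)
\]
to $g=\rho_\pm(\hat c)$ and $y=\rho_\pm(\hat\mu)$. It shows that $\rho_-(\hat\mu)$ has trace $2$. Comparing $\hat c$ and $\hat c\hat\mu$, we also see that $\rho_-(\hat\mu)$ and $u$ agree in the abelianization of $G$. Hence $\rho_-(\hat\mu)\sim u$. We conjugate $\rho_-$ so that $\rho_-(\hat\mu)=u$.

\textbf{Step $2$: for $\eta\in\mathcal H$, the elements $\rho_\pm(\eta)$ are conjugate by a power of $u$.}
Both have non-zero image under $\pr$, so
\[
\rho_\pm(\eta)=u^{k_\pm}P_\pm\,u^{m_\pm-k_\pm},
\]
where $P_\pm$ are non-empty reduced words that begin and end with letters from $A$. For at least four $i\in\{0,\dots,5\}$, both $m_++i$ and $m_-+i$ are non-zero. For these $i$, the words $P_+u^{m_++i}$ and $P_-u^{m_-+i}$ are cyclic permutations of each other, by Lemma \ref{lem:G}(3). In particular, the sums of the squares of their $u$-exponents agree. So $(m_++i)^2-(m_-+i)^2$ takes the same value for these $i$, whence $m_+=m_-$. Lemma \ref{lem:necklace} now gives $P_+=P_-$.

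\textbf{Step $3$: one power of $u$ works for all $\eta$.}
Conjugate $\rho_-$ by a power of $u$ so that $\rho_-(\hat c)=\rho_+(\hat c)$. Let $\rho_-(\eta)=u^k\rho_+(\eta)u^{-k}$. The two images of $\hat c\hat\mu^i\eta\hat\mu^j$ are conjugate to
\[
P_0\,u^{i+m}\,P\,u^{j+m'}\qquad\text{and}\qquad P_0\,u^{i+m+k}\,P\,u^{j+m'-k}.
\]
Here $P_0,P$ are the words of Step $2$ for $\hat c$ and $\eta$, and $m,m'$ do not depend on $i,j$. Choose one value of $j$ and two values of $i$ for which all four exponents are non-zero. Comparing sums of squares as before gives $k=0$.

Thus $\rho_+$ and $\rho_-$ agree on $\hat\mu$ and on $\mathcal H$. For each generator $x$, the element $\rho_+(x)^{-1}\rho_-(x)$ therefore commutes with $u$ and with $\rho_+(\hat c)u\rho_+(\hat c)^{-1}$. It is trivial by Lemma \ref{lem:G}(2).
\end{proof}

\section{The twisting theorem}\label{sec:twist}

\begin{theorem}\label{thm:twist}
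Let $M$ be a marked manifold over $F=F'\ast\langle t\rangle$, and let $1\neq c\in F'$. Let $\nu$ be the automorphism of $F$ that fixes $F'$ and sends $t$ to $c^2t$. Then there is a marked manifold $M^*\subset M$ over $F$ with the following properties.
\begin{itemize}
\item[(a)] If $h:F\to\Gamma$ is geometric for $M$, then $h\nu^k$ is geometric for $M^*$ for all $k\in\Z$.
\item[(b)] If $\alpha:F\to A$ is algebraic for $M^*$ and $\alpha(c)\neq0$, then there is a homomorphism $\alpha'$, algebraic for $M$, such that
\[
\alpha'|_{F'}=\alpha|_{F'}\qquad\text{and}\qquad\alpha'(t)-\alpha(t)\in\mathbb Q\,\alpha(c).
\]
\end{itemize}
\end{theorem}

We would like to cut $M$ along a surface dual to $t$, and reglue only along the curves supplied by Proposition \ref{prop:test}. These curves cross, and each crossing will be removed with a copy of the following handlebody.

\begin{lemma}\label{lem:crossing}
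Let $B$ be a ball with two $1$-handles, whose cores give generators $b_1,b_2$ of $\pi_1(B)$. Define $\varphi:\pi_1(B)\to\Z$ by $\varphi(b_1)=-1$ and $\varphi(b_2)=1$. Then $\partial B$ contains a simple closed curve $d$ representing $b_1^2b_2^3$, and a one-holed torus $T$ disjoint from $d$, such that $\varphi$ vanishes on every loop in $T$.
\end{lemma}
\begin{proof}
View $B$ as a boundary connected sum of two solid tori, and let $d$ be the band sum of a $(2,1)$-curve on the first and a $(3,1)$-curve on the second. Then $\varphi(d)=1$. On $H_1(\partial B)$, the map $\varphi$ is the intersection number with a class $x$, and $x\cdot[d]=1$.

We claim that $x$ is represented by a simple closed curve $d^*$ that meets $d$ transversely in one point. Start with any curve $d_0$ that meets $d$ once, with $[d_0]\cdot[d]=1$. Then $x=[d_0]+k[d]+l[y]$ for some non-separating simple closed curve $y$ disjoint from $d\cup d_0$. A band sum of $y$ and a parallel copy of $d$ is a curve $y'$ disjoint from $d$, of class $[y]+[d]$. Suitable powers of the Dehn twists along $y'$ and $d$ preserve $d$ and take $[d_0]$ to $x$. This proves the claim. Let $T$ be the closure of $\partial B\setminus\Nb(d\cup d^*)$.
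\end{proof}

We fix a disk $D$ in the interior of $T$. After an isotopy, $D$ lies on the $0$-handle of $B$.

\begin{proof}[Proof of Theorem \ref{thm:twist}]
The manifold $M^*$ is built in Steps $1$ and $2$. Properties (a) and (b) are proved in Steps $3$ and $4$.

\textbf{Step $1$: a connected surface dual to $t$.}
Extend $t$ to a basis of $F$ by a basis of $F'$. Realize $\omega$ by a map $\Phi$ from $M$ to the corresponding rose, which sends the $E_j$ to the vertex and is transverse to the midpoints of the petals. Let $Q_t$ be the preimage of the midpoint of $t$, a co-oriented properly embedded surface. Choose $\Phi$ so that $Q_t$ has the fewest components.

Then $Q_t$ is connected, by Stallings' binding tie argument \cite{Sta}, which we recall. If it is not, then since $\omega$ is onto, two different components are joined by a path whose image is a null-homotopic loop. Take such a path meeting $Q_t$ transversely in the fewest points, and cut it at these points. Its image lifts to a closed path in the universal cover of the rose. So one of the pieces leaves and returns to the same lift of the midpoint, on the same side. By minimality, this piece joins two different components. We may take it to be an arc missing the $E_j$. A homotopy of $\Phi$ then tubes the two components together along it, a contradiction.

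A path in $M$ spells an element of $F$ by its crossings with the preimages of the midpoints. We base $M$ just on the negative side of $Q_t$, and take $\omega$ to be given by spelling. The group $\pi_1(M)$ is generated by the loops that miss $Q_t$, and one loop that spells $tg$ with $g\in F'$. Applying the retraction $F\to F'$ with $t\mapsto g^{-1}$, we see that loops missing $Q_t$ spell all of $F'$.

Take a thin collar of $Q_t$ on its negative side, with the base point on its frontier. Attach to it a $1$-handle whose core misses $Q_t$ and the $E_j$ and spells $c$. Join $\Nb(E_0)$ to the collar by a second $1$-handle that misses $Q_t$ and the other $E_j$. Call the result $\Omega$. Its frontier in $M$ consists of $Q_t$ and a connected surface $Q^\flat$. Since $\omega$ kills the loops in $Q_t$ and in $E_0$, there is a homomorphism $e:H_1(\Omega)\to\Z$ with
\begin{equation}\label{eq:e}
\omega(g)=c^{e(g)}\qquad\text{for all }g\in\pi_1(\Omega).
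\end{equation}
Let $Q\subset\Omega$ be a nearby parallel copy of $Q^\flat$, co-oriented away from $Q^\flat$. It is homologous to $Q_t$, and hence non-separating. It carries a loop $\hat c$ with $e(\hat c)=1$. It also carries a loop $\hat\mu$ that is freely homotopic to $\mu$ through the region on the positive side of $Q$.

\textbf{Step $2$: construction of $M^*$.}
Apply Proposition \ref{prop:test} to $\pi_1(Q)$, $\hat\mu$ and $\hat c$. Represent the elements of $\mathcal T$ by closed curves in general position in the interior of $Q$, the \emph{test curves}. On each of them $e$ is $1$ or $2$.

Choose disjoint small disks $D_j\subset Q$ around the double points. Let $v_j$ be a loop in $Q$, based in $D_j$, with $e(v_j)=1$. In the product region between $Q$ and $Q^\flat$, embed disjoint copies $(B_j,T_j,D_j,d_j)$ of $(B,T,D,d)$ so that
\begin{itemize}
\item $B_j$ meets the boundary of the product region exactly in $D_j$;
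\item the inclusion sends $g\in\pi_1(B_j)$ to $v_j^{2\varphi(g)}$;
\item both $1$-handles of $B_j$ are locally knotted.
\end{itemize}
This only requires choosing disjoint arcs in given homotopy classes.

Let $Q'$ be obtained from $Q$ by replacing each $D_j$ with $\overline{\partial B_j\setminus D_j}$. It is connected and separates $Q^\flat$ from $Q_t$ in $\Omega$, with the $B_j$ on its positive side. The surface $\overline{T_j\setminus D_j}$ has genus one. So the two crossing arcs in $D_j$ can be replaced by disjoint arcs in $\overline{T_j\setminus D_j}$ with the same endpoints. This turns each test curve $\gamma$ into a simple closed curve $\gamma'\subset Q'$, and
\begin{equation}\label{eq:reroute}
\gamma'\text{ differs from }\gamma\text{ by the insertion of loops in the }T_j.
\end{equation}
The curves $\gamma'$ and $d_j$ are pairwise disjoint. Let $C$ be their union, and let $\Nb(C)\subset Q'$ be the union of their annular neighborhoods. By Lemma \ref{lem:crossing}, $e(\gamma')=e(\gamma)\in\{1,2\}$ and $e(d_j)=2$.

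Take a thin bicollar $Q'\times[-1,1]$ and put
\[
M^*=\big(M\setminus(Q'\times(-1,1))\big)\cup\big(\Nb(C)\times[-1,1]\big).
\]
Since $Q'$ is connected, any path in $M$ can be homotoped to cross $Q'$ only within $\Nb(C)$. So $M^*$ is connected and $\pi_1(M^*)\to\pi_1(M)$ is onto. We mark $M^*$ by $E_0,\dots,E_r$, the local exteriors of the handles of the $B_j$, and the restriction of $\omega$.

\textbf{Step $3$: proof of \textup{(a)}.}
The components of $\Nb(C)$ are disjoint properly embedded annuli in $M^*$. Let $\tau$ be the homeomorphism of $M^*$ that twists twice along those whose core has $e=1$, and once along those whose core has $e=2$. We choose the directions so that a path crossing an annulus positively picks up a loop with $e=2$.

Let $\delta$ be a path in $\Omega\cap M^*$ with endpoints on $Q^\flat\cup Q_t$. Then
\[
e\big(\tau(\delta)\,\delta^{-1}\big)=2\,(\delta\cdot Q').
\]
The intersection number is $1$ if $\delta$ runs from $Q^\flat$ to $Q_t$, is $-1$ if it runs the other way, and is $0$ otherwise. Close $\delta$ up to a based loop by paths in $\Omega$. At an endpoint on $Q_t$ we use a path in the collar, which spells the identity. By \eqref{eq:e}, the element spelled by $\tau(\delta)$ is obtained from the one spelled by $\delta$ by multiplying on the right by $c^2$ if $\delta$ ends on $Q_t$, and on the left by $c^{-2}$ if $\delta$ starts on $Q_t$.

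As $\tau$ is the identity outside $\Omega$, its effect on the word spelled by any loop is the substitution $t\mapsto c^2t$. Thus $\omega\tau_*=\nu\omega$ on $\pi_1(M^*)$. If an embedding $f:M\to V$ induces $\kappa\omega$, then $f\tau^k:M^*\to V$ is an embedding that induces $\kappa\nu^k\omega$. This proves (a).

\textbf{Step $4$: proof of \textup{(b)}.}
Let $\rho$ be an admissible representation for $M^*$ with $\pr\circ\rho=\alpha\omega$. Let $W$ be $M^\circ$ cut along $Q$, and let $Q_+,Q_-\subset\partial W$ be the two copies of $Q$. The $B_j$ lie in $W$ and meet its boundary in $Q_-$. Put $Z=\overline{W\setminus\bigcup B_j}$. Both $W$ and $Z$ are connected. Cutting $M^\circ$ along $Q'$ instead gives $Z$ with each $B_j$ attached along the copy of $D_j$ in $Q_+$. In this way we regard $Z$ and the $B_j$ as subsets of $(M^*)^\circ$.

The map $\pi_1(Z)\to\pi_1(W)$ is onto, and its kernel is normally generated by the meridians of the handles of the $B_j$. These meridians lie in the local exteriors, so $\rho$ kills them. Hence the restriction of $\rho$ to $Z$ descends to
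\[
\rho_W:\pi_1(W)\to G,\qquad\text{with }\pr\circ\rho_W=\alpha\omega.
\]
Let $\sigma_j$ be the restriction of $\rho$ to $B_j\subset(M^*)^\circ$.

\textbf{Claim $1$: $\sigma_j$ kills every loop in $T_j$.}
The two push-offs of $d_j$ are freely homotopic in $(M^*)^\circ$. The positive one lies in $B_j$ and represents $b_1^2b_2^3$. The negative one lies in $Z$ and is homotopic in $W$ to the square of the copy of $v_j$ in $Q_-$. So $\sigma_j(b_1)^2\sigma_j(b_2)^3$ is a square, and $\sigma_j$ has abelian image by Lemma \ref{lem:G}(4). Moreover,
\[
\pr\sigma_j(g)=2\varphi(g)\,\alpha(c),\qquad\alpha(c)\neq0.
\]
By Lemma \ref{lem:G}(1), $\sigma_j$ kills $\Ker\varphi$. The claim now follows from Lemma \ref{lem:crossing}.

\smallskip
Choose a point $q\in Q$ outside the disks $D_j$, and a loop $\lambda$ that crosses $Q$ once, positively, at $q$ and otherwise lies in $Z$. Use $\lambda$ to connect base points, and let $\iota_\pm:\pi_1(Q,q)\to\pi_1(W)$ be induced by $Q\cong Q_\pm$. By van Kampen's theorem,
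\begin{equation}\label{eq:hnn}
\pi_1(M^\circ)=\big\langle\,\pi_1(W),\lambda\ \big|\ \lambda\,\iota_+(g)\,\lambda^{-1}=\iota_-(g),\ g\in\pi_1(Q,q)\,\big\rangle.
\end{equation}
Put $\rho_\pm=\rho_W\iota_\pm$. Up to conjugation, these representations do not depend on $q$ or $\lambda$.

\textbf{Claim $2$: if $q$ lies on a test curve $\gamma$, then}
\begin{equation}\label{eq:conj}
\rho(\lambda)\,\rho_+(\gamma)\,\rho(\lambda)^{-1}=\rho_-(\gamma).
\end{equation}
In this case $\lambda$ lies in $(M^*)^\circ$, where it conjugates the positive push-off of $\gamma'$ to the negative one. The positive push-off has image $\rho_+(\gamma)$, by \eqref{eq:reroute} and Claim $1$. The negative push-off lies in $Z$. Loops in $T_j$ are null-homotopic in $W$, since $\pi_1(B_j)\to\pi_1(W)$ factors through $\varphi$. So by \eqref{eq:reroute} the negative push-off has image $\rho_-(\gamma)$. This proves the claim.

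\smallskip
We have $\rho_+(\hat\mu)\sim\rho(\mu)\sim u$ and $\pr\rho_+(\hat c)=\alpha(c)\neq0$. By Claim $2$ and Proposition \ref{prop:test}, $\rho_+$ and $\rho_-$ are conjugate. So by \eqref{eq:hnn}, $\rho_W$ extends to a representation $\rho'$ of $\pi_1(M^\circ)$. It is admissible, because $\mu$ and $E_1,\dots,E_r$ lie in $Z$.

The homomorphisms $\pr\circ\rho'$ and $\alpha\omega$ agree on $\pi_1(W)$. They therefore differ by a vector $w\in A$ times the intersection number with $Q$, which is the exponent sum of $t$ under $\omega$. Hence $\pr\circ\rho'=\alpha'\omega$, where $\alpha'$ agrees with $\alpha$ on $F'$ and $\alpha'(t)=\alpha(t)+w$.

It remains to locate $w$. Since $\chi\rho_+(\hat\mu)=1$, one of the test curves $\gamma\in\{\hat c,\hat c\hat\mu\}$ has $\chi\rho_+(\gamma)\neq0$. Take $q$ on this curve. By \eqref{eq:hnn} and \eqref{eq:conj}, the element $\rho(\lambda)^{-1}\rho'(\lambda)$ commutes with $\rho_+(\gamma)$. By Lemma \ref{lem:G}(1), the two lie in a cyclic group. Their images under $\pr$ are $w$ and $\alpha(c)$, so $w\in\mathbb Q\,\alpha(c)$.
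\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

We first carry out the reduction for an abstract group.

\begin{proposition}\label{prop:reduction}
Let $\psi=(\psi_1,\psi_2):\Gamma\to A$ be an epimorphism such that $\Ker\psi_1$ and $\Ker\psi_2$ are finitely generated, and let $S\subset\mathbb N$ be recursively enumerable. There exist a free group $F$, a marked manifold $M\subset\sphere$ over $F$ with connected boundary, and a computable sequence $h_n:F\to\Gamma$ such that
\begin{itemize}
\item[(a)] if $n\in S$, then $h_n$ is geometric for $M$;
\item[(b)] if $\psi h_n$ is algebraic for $M$, then $n\in S$.
\end{itemize}
\end{proposition}
\begin{proof}
\textbf{Step $1$: the equations.}
By the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{Mat}, there is an integer polynomial with a parameter $n$ that has an integer zero exactly when $n\in S$. Introducing unknowns for intermediate products, we rewrite its vanishing as a system
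\begin{equation}\label{eq:system}
L_s(\xi)\,L'_s(\xi)=L''_s(\xi),\qquad s=1,\dots,l.
\end{equation}
Here $L_s,L_s',L_s''$ are integer linear forms in $\xi=(\xi_0,\dots,\xi_m)$, with $\xi_0=1$ and $\xi_1=n$.

We may assume that every solution of \eqref{eq:system} in $\frac12\Z$ is integral. To arrange this, add for each unknown a new unknown equal to its square. If a number and its square both lie in $\frac12\Z$, then both are integers.

\textbf{Step $2$: the manifold.}
Take generators $\mathsf a,\mathsf b,\sx_0,\dots,\sx_m,\sy_1,\dots,\sy_l$. For a linear form $L=\sum k_i\xi_i$, write $\sx^L=\sx_0^{k_0}\cdots\sx_m^{k_m}$. Put
\[
c_s=\sx^{L_s}\mathsf b^2,\qquad
w_{s,1}=\sy_s\,\sx^{-2L''_s-2L'_s},\qquad
w_{s,2}=\sy_s\,\sx^{-2L''_s}.
\]
Apply Proposition \ref{prop:initial} with these generators as the $s_k$. The index $i$ there now runs through the pairs $(s,\varepsilon)$ with $1\leq s\leq l$ and $\varepsilon\in\{1,2\}$, and there is one $p_{s,\varepsilon,j}$ for each element of a finite generating set of $\Ker\psi_\varepsilon$. We obtain $F$ and $M_0$. From now on we use the basis of $F$ in which each $z_{s,\varepsilon}$ is replaced by $z'_{s,\varepsilon}=w_{s,\varepsilon}^{-1}z_{s,\varepsilon}$.

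Starting from $M_0$, apply Theorem \ref{thm:twist} successively with
\begin{equation}\label{eq:moves}
(t,c)=(\sy_1,c_1),\ \dots,\ (\sy_l,c_l),\ (\sx_2,\mathsf a),\ \dots,\ (\sx_m,\mathsf a).
\end{equation}
Each time, $F'$ is generated by the basis elements other than $t$. Finally apply Lemma \ref{lem:connected}, and call the result $M$.

Choose $a,b\in\Gamma$ with $\psi(a)=(1,1)$ and $\psi(b)=(1,0)$. Let $h_n$ send $p_{s,\varepsilon,j}$ to the $j$-th generator of $\Ker\psi_\varepsilon$, and let
\[
h_n(\mathsf a)=a,\qquad h_n(\mathsf b)=b,\qquad h_n(\sx_0)=a^2,\qquad h_n(\sx_1)=a^{2n}.
\]
All other basis elements are sent to $1$.

\textbf{Step $3$: proof of \textup{(a)}.}
Let $\xi$ be an integer solution of \eqref{eq:system}. Define $h$ on the basis like $h_n$, except that
\[
h(\sx_i)=a^{2\xi_i},\qquad h(\sy_s)=h(c_s)^{2L'_s(\xi)}.
\]
With all forms evaluated at $\xi$, we have
\[
\psi h(c_s)=(2L_s+2,\,2L_s),\qquad \psi h(\sy_s)=(4L''_s+4L'_s,\,4L''_s).
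\]
Hence $h(z_{s,\varepsilon})=h(w_{s,\varepsilon})$ lies in $\Ker\psi_\varepsilon$, and $h$ is geometric for $M_0$ by Proposition \ref{prop:initial}(a). At each stage of \eqref{eq:moves}, the value on $t$ is an even power of the value on $c$. Theorem \ref{thm:twist}(a) lets us reset it to $1$, without changing the values on the other basis elements. At the end we find that $h_n$ is geometric for $M$.

\textbf{Step $4$: proof of \textup{(b)}.}
Suppose $\psi h_n$ is algebraic for $M$. Apply Lemma \ref{lem:connected}, and then Theorem \ref{thm:twist}(b) to the stages of \eqref{eq:moves} in reverse order. The value on $\mathsf a$ is $(1,1)$. So the first applications change the values on $\sx_m,\dots,\sx_2$ to vectors $(2\xi_i,2\xi_i)$ with $\xi_i\in\frac12\Z$. Evaluate all forms at this $\xi$. The value on $c_s$ is now $(2L_s+2,2L_s)\neq0$, so the theorem applies to the remaining stages too.

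We obtain a homomorphism $\alpha$, algebraic for $M_0$, with
\[
\alpha(\sx_i)=(2\xi_i,2\xi_i),\qquad
\alpha(\sy_s)=r_s\,(2L_s+2,\,2L_s)\quad\text{for some }r_s\in\mathbb Q.
\]
It agrees with $\psi h_n$ on the other basis elements. Proposition \ref{prop:initial}(b) gives $\alpha_\varepsilon(w_{s,\varepsilon})=\alpha_\varepsilon(z_{s,\varepsilon})=0$, that is,
\[
\alpha(\sy_s)=(4L''_s+4L'_s,\,4L''_s).
\]
Comparing the two expressions, we get $r_s=2L'_s$ and then $L_sL'_s=L''_s$. So $\xi$ solves \eqref{eq:system}. It is integral by Step $1$, and $n\in S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We need a subgroup $\Gamma\leqslant\pi_1(N)$ that consists of orientation-preserving loops, has property (C), and admits an epimorphism $\psi$ as in Proposition \ref{prop:reduction}.

\textbf{Case $1$: $\pi_1(N)$ contains $\Z^2$.}
Let $\Gamma\cong A$ be the orientation-preserving part of this subgroup, and let $\psi$ be the identity. Here the pair $(\Gamma,\psi)$ does not depend on $N$.

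\textbf{Case $2$: $\pi_1(N)$ contains the group of a closed hyperbolic $3$-manifold.}
By \cite[Theorem 9.2]{Ago}, such a manifold virtually fibers over the circle, and its group virtually maps onto a non-abelian free group. So some finite cover $N'$ is orientable and fibered with $b_1(N')\geq2$. We may also assume that $\Gamma=\pi_1(N')$ preserves orientation in $N$.

Let $\psi_1\in H^1(N';\Z)$ be a primitive fibered class, and let $\psi_1,\psi'$ be part of a basis. The fibered classes are the integral points of an open cone \cite{Thu}. So $\psi_2=k\psi_1+\psi'$ is fibered for large $k$. Then $\psi=(\psi_1,\psi_2)$ is onto, and both kernels are fundamental groups of closed surfaces.

\smallskip
In either case, take $M$ and $h_n$ from Proposition \ref{prop:reduction}. Fix a map $\Phi$ from $M$ to a rose that induces $\omega$. Let $f_n$ be $\Phi$ followed by a map of the rose to $N$ that induces $h_n$. Only one petal depends on $n$, and it runs $2n$ times around a fixed loop. So the sequence $f_n$ is computable.

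$(1)\Rightarrow(2)$. If $n\in S$, then $h_n$ is geometric. Since handlebodies are aspherical, the embedding $M\to V$ factors through $\Phi$ up to homotopy. Hence $f_n$ is homotopic to this embedding followed by a map $V\to N$ that takes $\pi_1(V)$ into $\Gamma$. The latter map is homotopic to an embedding. Indeed, it can be made injective on a rose spine of $V$, and since the petals preserve orientation, a regular neighborhood of the image is a copy of $V$.

$(2)\Rightarrow(3)$ is clear.

$(3)\Rightarrow(1)$. Let $Y$ be the cover of $N$ with group $\Gamma$, which is orientable. An embedding as in (3) lifts to an embedding $M\to Y$ that induces $h_n\omega$. By Lemma \ref{lem:necessary}, $\psi h_n$ is algebraic, so $n\in S$.
\end{proof}

In the remaining proofs, $S$ is recursively enumerable but not recursive.

\begin{proof}[Proof of Corollary \ref{cor:closed}]
Consider the prime decomposition of $N$, or of its orientation cover if $N$ is non-orientable. If no summand is aspherical, its group is a free product of finite and infinite cyclic groups, and $\pi_1(N)$ is virtually free. By geometrization, an aspherical summand is hyperbolic or has $\Z^2$ in its fundamental group; see \cite[Chapter 1]{AFW1}. So Theorem \ref{thm:main} applies.
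\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:periodic}]
Let $K$ be a special spine of $M$. By Casler's theorem \cite{Cas} (see also the proof of \cite[Theorem 1.1.17]{Matv}), such a spine exists, and a homeomorphism between special spines extends to their regular neighborhoods. So every embedding of $K$ in the interior of $N$ extends to an embedding of $M$. Therefore $f_n|_K$ is homotopic to an embedding exactly when $f_n$ is.

For the second statement take $N=\R^3/\Z^k$. A class in $H^1(K;\Z^k)$ determines both a $k$-periodic $2$-complex and a homotopy class of maps $K\to N$. The periodic embeddings of the complex are precisely the lifts of the embeddings in this homotopy class.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:surfaces}]
Apply Proposition \ref{prop:reduction} with $\Gamma=A$ and $\psi=\mathrm{id}$. Let $X$ be obtained by joining two further trefoil exteriors $E^1,E^2$ to $M$ with $1$-handles, and let $m_i\subset\partial E^i$ be a meridian. Write $h_n\omega=(\beta_1,\beta_2)$. Let $J_i\subset M$ be a properly embedded surface dual to $\beta_i$ that misses the feet of the handles, and put
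\[
y_i=[m_i]-[\partial J_i]\in H_1(\Sigma),\qquad i=1,2.
\]
These classes are computable from $n$.

Composing with a reflection if necessary, we need only consider orientation-preserving embeddings $X\subset\sphere$. By Alexander duality, $y_i$ vanishes in the complement exactly when it has linking number zero with every cycle $x$ in the interior of $X$. This means that
\begin{equation}\label{eq:linking}
\lk(m_i,x)=\beta_i(x)\ \text{ for $x$ in $M$},\qquad
\lk(m_i,x)=0\ \text{ for $x$ in $E^1\cup E^2$}.
\end{equation}
Put $Y=\overline{\sphere\setminus(E^1\cup E^2)}$. Two applications of Lemma \ref{lem:trefoil} show that $\pi_1(Y)$ is free. Linking with $m_1$ and $m_2$ defines an epimorphism $\pi_1(Y)\to A$. If \eqref{eq:linking} holds, then Lemma \ref{lem:necessary}, applied to $M\subset Y$, shows that $h_n$ is algebraic. So $n\in S$.

Conversely, let $n\in S$. Embed $E^1,E^2$ in disjoint balls as cubes with knotted holes, so that each $m_i$ bounds a disk in $Y$. This gives the second half of \eqref{eq:linking}. Since $h_n$ is geometric, $h_n\omega$ is induced by an embedding $M\to V$ followed by a homomorphism $\pi_1(V)\to A$. Lift this homomorphism to $\pi_1(Y)$ and realize it by an embedding of $V$ in the interior of $Y$. Either orientation of $V$ can be used, so we may assume that $M\to Y$ preserves orientation. The three pieces $M,E^1,E^2$ have connected boundaries, so their complement is connected and the two $1$-handles can be added. The resulting embedding of $X$ satisfies \eqref{eq:linking}.
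\end{proof}

\section{An example and open cases}\label{sec:examples}

\subsection{Example}
Let $N$ be the $3$-torus. Homotopy classes of maps $M\to N$ form the lattice $H^1(M;\Z^3)$, and the classes of the maps $f_n$ form an arithmetic progression $\alpha+n\alpha'$ in it. Taking $S$ to be the set of primes, we get a compact $3$-manifold $M\subset\sphere$ and classes $\alpha,\alpha'$ such that, for $n\geq0$, the class $\alpha+n\alpha'$ contains an embedding if and only if $n$ is prime.

\subsection{Open cases}
The closed targets not covered by Corollary \ref{cor:closed} are those with virtually free fundamental group. The method does not reach them, because no subgroup of such a group admits an epimorphism as in Proposition \ref{prop:reduction}. For the same reason we do not know whether the realization problem is decidable when the target is a handlebody. Finally, the proof relies on the trefoil exteriors inside $M$, and we do not know whether $M$ can be taken to be hyperbolic.

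\end{document}
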